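\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{corollary}[theorem]{\bf Corollary}
\numberwithin{equation}{section}
\newcommand\R{\mathbb{R}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\re{\operatorname{Re}}
\newcommand\im{\operatorname{Im}}
\newcommand\nn{\mathbf{n}}

\begin{document}

\title[Almost isospectral convex domains]{Almost isospectral convex domains and analytic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two bounded convex plane domains with real analytic boundaries are isospectral as soon as their Dirichlet eigenvalues agree with finitely many exceptions. No symmetry or genericity is assumed. This answers, for convex analytic domains, a question from Yau's 1982 list of problems. One may even allow $o(\sqrt N)$ exceptions among the first $N$ eigenvalues, and the same holds for the Neumann problem. We also obtain the corresponding theorem, with an optimal bound on the number of exceptions, for all closed real analytic manifolds of odd dimension.
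\end{abstract}
\maketitle

\section{Introduction}

Much of what is known about the inverse spectral problem for the Laplacian is extracted from the asymptotic behavior of the large eigenvalues. It is therefore natural to wonder whether the small ones carry any information of their own. For a Sturm--Liouville operator they do, since a single Dirichlet eigenvalue can be moved while all the others stay fixed, see P\"oschel and Trubowitz~\cite{PT}. For the Dirichlet problem on bounded smooth plane domains, Yau~\cite[Problem~68]{Yau} raised the following question:

\emph{If two spectra coincide apart from finitely many exceptional places, must they be identical?}

He also asked what happens when the exceptional set is infinite but has density zero. We show that the answer to the first question is affirmative for all convex domains with real analytic boundary, and that it remains so with $o(\sqrt N)$ exceptions among the first $N$ eigenvalues, cf. Theorem~\ref{main} and Corollary~\ref{places}. Our proof does not cover nonconvex or merely smooth domains, nor arbitrary sets of density zero.

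Two groups of earlier results are closest to ours. The first concerns locally symmetric spaces, where an exact trace formula is available. Finite exceptional sets were excluded by Elstrodt, Grunewald and Mennicke~\cite{EGM} for hyperbolic $3$--manifolds and by Bhagwat and Rajan~\cite{BR} for compact locally symmetric spaces of rank one. Kelmer~\cite{Kelmer} then allowed $o(\sqrt E)$ exceptions below $E$; see also Rueckriemen~\cite{Ru} for quantum graphs. The second group relies on parity. The heat expansion of a closed manifold of odd dimension has no integer powers of time, and Aldana and P\'erez~\cite{AP} showed that the spectra of two such manifolds cannot differ in just one eigenvalue. In Theorem~\ref{odd} we reach Kelmer's threshold for every analytic metric in odd dimension, and in that class it cannot be improved.

Neither method applies to a plane domain. There is no formula of Selberg type, and the heat expansion contains integer as well as half-integer powers, so it can absorb finitely many eigenvalues. Of course, the answer is affirmative in any class of domains which are determined by the singularities of the wave trace, such as the generic analytic domains with a mirror symmetry of Zelditch~\cite{Zelditch}. To our knowledge, no such determination is available for all convex analytic domains, and we do not try to recover the domain.

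Instead, we move the exceptional eigenvalues to the outside. As formal series, the interior and exterior boundary expansions differ only by the sign of the curvature. For an analytic boundary this becomes an identity between analytic functions of small time, see Theorem~\ref{reflection}; the underlying factorial growth of the Weyl series was studied by Berry and Howls~\cite{BH}. In the exterior itself, rays creeping around the obstacle produce analytic singularities, see Bardos, Lebeau and Rauch~\cite{BLR}. We therefore pass to its universal cover, a classical device of diffraction theory~\cite{Fr1}. There the trace is analytic for all positive times, cf. Theorem~\ref{exterior}, whose proof combines complex scaling up to the boundary, as in Sj\"ostrand and Zworski~\cite{SZ}, with a scaling along the boundary. Hence an exceptional eigenvalue would produce an atom in a spectral measure of the cover. Rellich's identity~\cite{Rellich} and separation of variables rule this out.

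\section{Wave Traces of Convex Domains}

We begin by defining the traces and approximating them by problems on a fixed rectangle, whose coefficients can be made complex.

Let $\Omega\subset\R^2$ be a bounded convex domain with real analytic boundary of length $L$. Let $\gamma(s)$ be an arclength parametrization of $\partial\Omega$, let $\nn(s)$ be the outer unit normal and $k(s)\geq0$ the curvature. The $L$--periodic function $k$ is holomorphic and bounded in a strip around $\R$. Put
\begin{equation*}
X_-=\overline\Omega\qquad\mbox{and}\qquad X_+=\big(\R\times[0,\infty),\ (1+rk(s))^2ds^2+dr^2\big).
\end{equation*}
The map $(s,r)\mapsto\gamma(s)+r\nn(s)$ exhibits $X_+$ as the universal Riemannian cover of $\R^2\setminus\Omega$. We write $D_-=X_-$ and $D_+=[0,L)\times[0,\infty)$. Fix either the Dirichlet or the Neumann condition, and let $H_\pm\geq0$ be the corresponding self-adjoint realization of $-\Delta$ on $X_\pm$.

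We use two standard facts. First, $X_\pm$ has bounded geometry, so the kernel of the spectral projection of $H_\pm$ onto $[0,\lambda]$ is at most $C(1+\lambda)$ on the diagonal. Second, waves propagate with unit speed. Thus, if $f(\lambda)=O(\lambda^{-3/2})$ and the Fourier transform of $\omega\mapsto f(\omega^2)$ is supported in $[-t,t]$, then the continuous kernel of $f(H_\pm)$ near $(x,x)$ depends only on the geometry and the boundary condition near the closed ball of radius $t$ about $x$.

Consider the entire function
\begin{equation*}
S(t,\lambda)=\frac12\,\partial_\lambda^2\,\frac{\sin t\sqrt\lambda}{\sqrt\lambda}.
\end{equation*}
It is odd in $t$, and the second fact applies to $f=S(t,\cdot)$. For $t,\lambda\geq0$ and $\re\kappa>0$,
\begin{equation}\label{S}
|S(t,\lambda)|\leq Ct^5(1+t^2\lambda)^{-3/2},\qquad \int_0^\infty e^{-\kappa t}S(t,\lambda)\,dt=(\lambda+\kappa^2)^{-3}.
\end{equation}
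On $\R^2$ the kernel of $S(t,-\Delta)$ equals $t^3/48\pi$ on the diagonal, and the Laplace transform of this value is $1/8\pi\kappa^4$. We define
\begin{equation*}
w_\pm(t)=\int_{D_\pm}\Big(S(t,H_\pm)(x,x)-\frac{t^3}{48\pi}\Big)dx,\qquad F_\pm(\kappa)=\int_0^\infty e^{-\kappa t}w_\pm(t)\,dt.
\end{equation*}
The first integrand is $O(t^3+t^5)$ and vanishes at distance greater than $t$ from the boundary. So $w_\pm$ is real and continuous on $[0,\infty)$, and
\begin{equation}\label{wbound}
|w_\pm(t)|\leq Ct^4(1+t)^3.
\end{equation}
In particular, $F_\pm$ is holomorphic for $\re\kappa>0$ and bounded for $\re\kappa\geq1$.

The next lemma collects the classical function theory that we need.

\begin{lemma}\label{ft}
\emph{(a)} Let $G$ be holomorphic with $|G|\leq M$ in $|z|<r$, and let $|G|\leq\eta\leq M$ on the real diameter. Then $|G|\leq\eta^{1/3}M^{2/3}$ in $|z|\leq r/2$.

\emph{(b)} Let $G$ be bounded and holomorphic on the quadrant $\re\kappa\geq1$, $\im\kappa\geq0$, with $G(\kappa)=O(e^{-T\kappa})$ for real $\kappa$. Then $G(\kappa)=O(e^{-T\re\kappa})$ on the quadrant.

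\emph{(c)} If a real, piecewise continuous, polynomially bounded function on $[0,\infty)$ has Laplace transform $O(e^{-T\kappa})$ for real $\kappa\geq1$, then it vanishes almost everywhere on $(0,T)$.
\end{lemma}
\begin{proof}
Part (a) is the two constants theorem in each half disc, where the diameter has harmonic measure at least $1-\frac4\pi\arctan\frac12>\frac13$ at points with $|z|\leq r/2$. Part (b) is the Phragm\'en--Lindel\"of theorem for $e^{T\kappa}G(\kappa)$. For (c), use (b) and its complex conjugate to push the line of integration to the right in the inversion formula for the second primitive of the function.
\end{proof}

Let $Q=(-2,2)\times(0,2)$, with coordinates $(\sigma,\rho)$, and let $\chi$ be the characteristic function of $(-1,1)\times(0,1)$. Let $\mathcal V$ be the space of functions in $H^1(Q)$ which vanish on the three sides $\sigma=\pm2$, $\rho=2$, and in the Dirichlet case also on $\rho=0$. Given complex functions $a,b\in L^\infty(Q)$ and $\kappa\neq0$, we look for $u\in\mathcal V$ such that
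\begin{equation}\label{weak}
\int_Q\Big(\frac ba\,u_\sigma\overline v_\sigma+\frac ab\,u_\rho\overline v_\rho+\kappa^2ab\,u\overline v\Big)=\int_Qab\,f\overline v\qquad\mbox{for all } v\in\mathcal V.
\end{equation}

\begin{lemma}\label{sector}
Suppose that $K^{-1}\leq|a|,|b|\leq K$ and that all values of $b/a$, $a/b$ and $\kappa^2ab$ lie in one closed sector with vertex $0$ and opening $\pi-\delta$, where $\delta>0$. Then \eqref{weak} has a unique solution $u=Rf$ for each $f\in L^2(Q)$, and $R^3$ is of trace class. The function
\begin{equation*}
\Psi(a,b,\kappa)=\Tr(\chi R^3)-\frac1{8\pi\kappa^4}\int_Q\chi\,ab
\end{equation*}
is holomorphic near $(a,b,\kappa)$ and satisfies $|\Psi|\leq C(K,\delta)|\kappa|^{-4}$.
\end{lemma}
\begin{proof}
Let $H_Q$ be the operator of the Euclidean Dirichlet integral on $\mathcal V$. It has at most $C\lambda$ eigenvalues in $[0,\lambda]$. After multiplication by a constant of modulus one, the form on the left of \eqref{weak} has real part at least $c(\|\nabla u\|^2+|\kappa|^2\|u\|^2)$ for $v=u$. By the Lax--Milgram lemma $R$ exists and $\|(H_Q+|\kappa|^2)^{1/2}R\|\leq C/|\kappa|$. Hence its Schatten norms satisfy
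\begin{equation*}
\|R^3\|_1\leq\|R\|_3^3\leq C|\kappa|^{-3}\Tr(H_Q+|\kappa|^2)^{-3/2}\leq C|\kappa|^{-4}.
\end{equation*}
Finally, $R:L^2(Q)\to\mathcal V$ is obtained by inverting a holomorphic family of isomorphisms, and the inclusion $\mathcal V\to L^2(Q)$ belongs to the third Schatten class. Thus $\Psi$ is holomorphic.
\end{proof}

Notice that $\Psi$ is even in $\kappa$ and that
\begin{equation}\label{scaling}
\Psi(za,zb,\kappa/z)=z^6\Psi(a,b,\kappa)\qquad\mbox{for } z\neq0.
\end{equation}
Whenever Lemma~\ref{sector} applies, we set
\begin{equation}\label{Phi}
\Phi(p,q,\kappa)=\frac1{2p}\int_0^L\Psi(a_s,q,\kappa)\,ds,\qquad a_s(\sigma,\rho)=p\big(1+q\rho\,k(s+p\sigma)\big).
\end{equation}

\begin{lemma}\label{local}
Let $\kappa\geq1$ be real.

\emph{(a)} Uniformly for $p,q$ in a compact subset of $(0,\infty)$,
\begin{equation*}
|\Phi(p,q,\kappa)-F_+(\kappa)|\leq Ce^{-\kappa\min(p,q)}.
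\end{equation*}

\emph{(b)} There are $p_0\in(0,1]$ and $C$ such that for all $0<p\leq p_0$
\begin{equation*}
|\Phi(\pm p,\pm p,\kappa)\mp F_\pm(\kappa)|\leq C\kappa^{-5}e^{-\kappa p/4}.
\end{equation*}
\end{lemma}
\begin{proof}
In these cases $R=(H_s+\kappa^2)^{-1}$, where $H_s$ is the nonnegative Laplacian of the real metric $a_s^2d\sigma^2+q^2d\rho^2$ with form domain $\mathcal V$. By \eqref{S}, $\Phi(p,q,\cdot)$ is the Laplace transform of
\begin{equation*}
w_{p,q}(t)=\frac1{2p}\int_0^L\Big(\Tr\big(\chi S(t,H_s)\big)-\frac{t^3}{48\pi}\int_Q\chi\,a_sq\Big)ds.
\end{equation*}

If $p,q>0$, the map $(\sigma,\rho)\mapsto(s+p\sigma,q\rho)$ embeds $Q$ isometrically in $X_+$. The support of $\chi$ is at distance at least $\min(p,q)$ from the three artificial sides. For $t<\min(p,q)$, finite propagation speed shows that the expression in parentheses is the integral of $S(t,H_+)(x,x)-t^3/48\pi$ over $(s-p,s+p)\times[0,\infty)$. Integrating in $s$ and using periodicity, we get $w_{p,q}(t)=w_+(t)$ for these $t$. Moreover, $w_{p,q}(t)=O(t^3)$ for all $t$, by \eqref{S} and the min-max principle. Together with \eqref{wbound}, this gives (a).

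For (b), choose $p_0$ so small that for $0<p\leq p_0$ the map
\begin{equation*}
(\sigma,\rho)\mapsto\gamma(s-p\sigma)-p\rho\,\nn(s-p\sigma)
\end{equation*}
embeds $\overline Q$ in a tubular collar of $X_-$, and $1-2pk\geq1/2$. The same argument shows that $w_{\pm p,\pm p}(t)=\pm w_\pm(t)$ for $t<p/2$, the sign coming from the prefactor in \eqref{Phi}. Now $H_s$ has at most $Cp^2\lambda$ eigenvalues in $[0,\lambda]$, so $|w_{\pm p,\pm p}(t)|\leq Cpt^3\leq 2Ct^4$ for $t\geq p/2$. The difference in (b) is therefore at most $C\int_{p/2}^\infty e^{-\kappa t}t^4(1+t)^3dt$, which gives the claim.
\end{proof}

\section{Continuation from the Interior to the Exterior}

We first show that for small times the two traces are the two halves of one analytic function.

\begin{theorem}\label{reflection}
There is a function $B$, holomorphic near $0$, such that
\begin{equation*}
w_+(t)=t^4B(t)\qquad\mbox{and}\qquad w_-(t)=t^4B(-t)
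\end{equation*}
for all sufficiently small $t>0$.
\end{theorem}
\begin{proof}
Choose $0<p_1\leq p_0$ such that $J_{s,p}=1+p\rho\,k(s+p\sigma)$ is defined and satisfies $|J_{s,p}-1|\leq1/2$ on $Q$ for all real $s$ and all complex $|p|<p_1$. For each integer $j\geq1$ put
\begin{equation*}
\Phi_j(\varepsilon)=\frac{j^5}2\int_0^L\Psi(J_{s,j\varepsilon},1,j)\,ds.
\end{equation*}
By Lemma~\ref{sector}, $\Phi_j$ is holomorphic and bounded by $Cj$ in the disc $|\varepsilon|<p_1/j$. For real $\varepsilon\neq0$, Eq.~\eqref{scaling} gives $\Phi(j\varepsilon,j\varepsilon,1/|\varepsilon|)=\varepsilon^5\Phi_j(\varepsilon)$. So Lemma~\ref{local}(b) yields
\begin{equation}\label{approx}
|\Phi_j(\pm1/\kappa)-\kappa^5F_\pm(\kappa)|\leq Ce^{-j/4}\qquad\mbox{for }\kappa>j/p_1.
\end{equation}

Let $G_1=\Phi_1$ and $G_j=\Phi_j-\Phi_{j-1}$ for $j\geq2$. In the disc $|\varepsilon|<p_1/j$ we have $|G_j|\leq Cj$, and by \eqref{approx} we have $|G_j|\leq Ce^{-j/4}$ on its real diameter. With $A=2/p_1$, Lemma~\ref{ft}(a) gives $|G_j|\leq Ce^{-j/16}$ for $|\varepsilon|\leq1/(Aj)$. Hence the Taylor coefficients of $G_j$ satisfy $|g_{jl}|\leq Ce^{-j/16}(Aj)^l$, and the entire function
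\begin{equation*}
B_j(t)=\sum_{l\geq0}\frac{g_{jl}\,t^l}{(l+4)!}\qquad\mbox{satisfies}\qquad|B_j(t)|\leq Ce^{-j/16+Aj|t|}.
\end{equation*}
For $|t|\leq t_0:=1/(32A)$ this is at most $Ce^{-j/32}$. Thus $B=\sum_jB_j$ converges uniformly on that disc.

If $\kappa\geq2Aj$, termwise integration gives
\begin{equation*}
\int_0^\infty e^{-\kappa t}t^4B_j(\pm t)\,dt=\kappa^{-5}G_j(\pm1/\kappa),
\end{equation*}
and the part of this integral over $t>t_0$ is at most $Ce^{-j/16}e^{-\kappa t_0/4}$. For large $\kappa$, sum over $j\leq N:=\lfloor\kappa/(2A)\rfloor$. The terms with $j>N$ contribute $O(e^{-N/32})$ to $B$, and $\sum_{j\leq N}G_j=\Phi_N$. By \eqref{approx} there is $c>0$ such that
\begin{equation*}
\int_0^{t_0}e^{-\kappa t}t^4B(\pm t)\,dt=F_\pm(\kappa)+O(e^{-c\kappa}).
\end{equation*}
The theorem now follows from Lemma~\ref{ft}(c).
\end{proof}

The interior trace meets the singularities caused by closed billiard trajectories. On the cover of the exterior, convexity prevents any singularity.

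\begin{theorem}\label{exterior}
The function $w_+$ is real analytic on $(0,\infty)$.
\end{theorem}
\begin{proof}
Fix $T>0$. We prove analyticity on $(0,T/6)$. Since $k\geq0$, the derivative $k'$ vanishes at every zero of $k$. By compactness there is a constant $\Lambda\geq2+8T^2\max|k'|$ such that
\begin{equation}\label{Lambda}
2T|k'|\leq\Lambda k+\frac1{4T}\qquad\mbox{on }\R.
\end{equation}
In \eqref{Phi} take $p=Te^z$ and $q=Te^{\Lambda z}$, with $z$ complex and small. Then
\begin{equation}\label{deriv}
\frac{\partial\log a_s}{\partial z}\Big|_{z=0}=1+\frac{T\rho\,(\Lambda k+T\sigma k')}{1+T\rho k}\in\Big[\frac12,\frac{3\Lambda}2\Big],
\end{equation}
where $k$ and $k'$ are evaluated at $s+T\sigma$. The lower bound follows from \eqref{Lambda}, and the upper bound from $1+\Lambda+4T^2\max|k'|\leq3\Lambda/2$.

Choose $z_0>0$ so small that for $|z|<z_0$ the functions $a_s$ are defined and uniformly bounded above and below in modulus, $|p|,|q|\geq T/2$, and $|\arg a_s|,|\arg q|\leq\pi/8$. For real $\kappa\geq1$, Lemma~\ref{sector} shows that $\Phi(p,q,\kappa)-F_+(\kappa)$ is holomorphic in $|z|<z_0$ and bounded independently of $\kappa$. It is $O(e^{-\kappa T/2})$ for real $z$, by Lemma~\ref{local}(a). By Lemma~\ref{ft}(a) it is $O(e^{-\kappa T/6})$ for $|z|\leq z_0/2$. We now fix $z=-i\theta$, with $\theta>0$ small, and write $\widetilde F(\kappa)=\Phi(p,q,\kappa)$. Thus
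\begin{equation}\label{close}
F_+(\kappa)-\widetilde F(\kappa)=O(e^{-\kappa T/6})\qquad\mbox{for real }\kappa\geq1.
\end{equation}

Put $\beta=-\arg q=\Lambda\theta$ and $\alpha=-\arg a_s$. By \eqref{deriv}, we can choose $\theta$ so small that
\begin{equation*}
\theta/4\leq\alpha\leq2\beta\leq\pi/8
\end{equation*}
for all $s,\sigma,\rho$. Let $\psi=\arg\kappa$. After multiplication by $e^{i\beta}$, the functions $q/a_s$, $a_s/q$ and $\kappa^2a_sq$ have the arguments
\begin{equation*}
\alpha,\qquad2\beta-\alpha\qquad\mbox{and}\qquad2\psi-\alpha.
\end{equation*}
All of them lie in $[-\pi/8,\pi/2]$ if $0\leq\psi\leq\pi/4$. All of them lie in $[0,\pi-\theta/8]$ if $\pi/4\leq\psi\leq\psi_0:=\pi/2+\theta/16$. By Lemma~\ref{sector}, $\widetilde F$ is holomorphic and $O(|\kappa|^{-4})$ on the whole sector $0\leq\arg\kappa\leq\psi_0$, which reaches beyond the imaginary axis.

Let $W(t)=\int_0^t(t-u)w_+(u)\,du$. Since $W$ is real, the inversion formula reads
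\begin{equation*}
W(t)=\frac1\pi\im\int_1^{1+i\infty}e^{\kappa t}\widetilde F(\kappa)\frac{d\kappa}{\kappa^2}+\frac1\pi\im\int_1^{1+i\infty}e^{\kappa t}\big(F_+(\kappa)-\widetilde F(\kappa)\big)\frac{d\kappa}{\kappa^2}.
\end{equation*}
For $t>0$ the first path can be turned onto the ray $1+e^{i\psi_0}[0,\infty)$. The resulting integral is holomorphic in $|\arg t|<\theta/16$. By \eqref{close} and Lemma~\ref{ft}(b), we have $F_+-\widetilde F=O(e^{-T\re\kappa/6})$ on the quadrant $\re\kappa\geq1$, $\im\kappa\geq0$. So for $0<t<T/6$ the second path can be turned onto $[1,\infty)$, and the resulting integral is holomorphic in $\re t<T/6$. Hence $w_+=W''$ is real analytic on $(0,T/6)$.
\end{proof}

It remains to describe the spectral side of $w_+$. Put $S_0=\lambda^{-1/2}\sin t\sqrt\lambda$ and $S_1=-\partial_\lambda S_0$. Differentiation gives
\begin{equation}\label{ladder}
\partial_tS_0=\cos t\sqrt\lambda,\qquad\partial_tS_1=\frac t2\,S_0,\qquad\partial_tS=\frac t4\,S_1.
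\end{equation}
Thus $\mathcal DS=\cos t\sqrt\lambda$ for $t>0$, where $\mathcal D=8\,\partial_t(t^{-1}\partial_t)^2$. For $\varphi\in C_c^\infty(\R)$ let $f_\varphi(\lambda)=\int\varphi(t)\cos t\sqrt\lambda\,dt$, and define an even distribution $U_+$ on $\R$ by
\begin{equation*}
\langle U_+,\varphi\rangle=\int_{D_+}\Big(f_\varphi(H_+)(x,x)-\frac1{4\pi}\int_0^\infty f_\varphi\,d\lambda\Big)dx.
\end{equation*}
The integrand has compact support. By Fubini's theorem, $U_+=\mathcal Dw_+$ on $(0,\infty)$.

\begin{lemma}\label{atoms}
There is a signed measure $\mu$ on $[0,\infty)$, without atoms and with total variation of polynomial growth, such that $-U_+''=\int\cos t\sqrt\lambda\,d\mu(\lambda)$ as distributions on $\R$.
\end{lemma}
\begin{proof}
We first check that $H_+$ has no eigenvalues. The part of $X_+$ lying over the complement of a large disc is the warped product $(\varrho_0,\infty)\times\R$ with metric $d\varrho^2+\varrho^2d\vartheta^2$. Let $H_+u=\lambda u$ with $\lambda>0$ and $u\in L^2$, and take the Fourier transform in $\vartheta$. For almost every $\xi$, the function $\widehat u(\cdot,\xi)$ belongs to $L^2(\varrho\,d\varrho)$ and solves Bessel's equation
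\begin{equation*}
v''+\varrho^{-1}v'+(\lambda-\xi^2\varrho^{-2})v=0.
\end{equation*}
No nonzero solution lies in this space. So $u$ vanishes on an open set, and hence everywhere. An eigenfunction with $\lambda=0$ would be constant, which is impossible since the area is infinite.

Let $\varphi$ be real and $f=f_\varphi$, so that $\lambda f=f_{-\varphi''}$. The kernel $K(x,y)$ of $f(H_+)$ is real, symmetric and smooth up to the boundary. In Cartesian coordinates put
\begin{equation*}
\Theta_{ij}(x)=\partial_{x_i}\partial_{y_j}K(x,y)\big|_{y=x},\qquad h(x)=-\Delta_xK(x,y)\big|_{y=x}.
\end{equation*}
These functions descend to $\R^2\setminus\Omega$. Since $K$ and $\Delta_xK$ are symmetric kernels, $\sum_i\partial_i\Theta_{ij}=\frac12\partial_j(\operatorname{tr}\Theta-h)$. This gives Rellich's identity in the form
\begin{equation*}
\operatorname{div}Y=2h,\qquad Y=2\Theta x-(\operatorname{tr}\Theta)\,x+hx.
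\end{equation*}
For large $|x|$ all these quantities take their Euclidean values, namely $h=h_0:=\frac1{4\pi}\int_0^\infty\lambda f\,d\lambda$, $\Theta=\frac12h_0I$ and $Y=h_0x$. Applying the divergence theorem to $Y-h_0x$, we obtain
\begin{equation}\label{rellich}
\langle-U_+'',\varphi\rangle=\int_{\R^2\setminus\Omega}(h-h_0)\,dx=|\Omega|\,h_0-\frac12\int_{\partial\Omega}Y\cdot\nn\,ds.
\end{equation}

By elliptic regularity up to the boundary, for each multi-index $|\alpha|\leq1$ there are $v_x^\alpha\in L^2(X_+)$, depending continuously on $x$, such that $\partial^\alpha u(x)=\langle(1+H_+)^2u,v_x^\alpha\rangle$ on the domain of $H_+^2$. If $\mathcal E$ is the spectral resolution of $H_+$, then
\begin{equation*}
\partial_x^\alpha\partial_y^\beta K(x,y)=\int f(\lambda)(1+\lambda)^4\,d\langle\mathcal E_\lambda v_y^\beta,v_x^\alpha\rangle,
\end{equation*}
and $h$ has such a representation with $\lambda f$ in place of $f$. These spectral measures have locally uniformly bounded total variation. They have no atoms, because $H_+$ has no eigenvalues. Hence the right side of \eqref{rellich} equals $\int f\,d\mu$ for a measure $\mu$ as required.
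\end{proof}

\section{Almost Isospectral Domains and Manifolds}

Given two spectra with multiplicity functions $m_1$ and $m_2$, write $\nu=m_1-m_2$. We call them \emph{almost isospectral} if
\begin{equation}\label{almost}
\sum_{\lambda\leq E}|\nu(\lambda)|=o(\sqrt E)\qquad\mbox{as }E\to\infty.
\end{equation}
The difference of the two wave traces is the even tempered distribution
\begin{equation*}
U(t)=\sum_\lambda\nu(\lambda)\cos t\sqrt\lambda.
\end{equation*}
If there are only finitely many exceptions, $U$ is entire. For the general case we use the following form of the Fabry--P\'olya gap theorem~\cite{Polya}, with a proof by the classical method of differential operators of infinite order.

\begin{lemma}\label{gap}
Assume \eqref{almost}. If $U$ is real analytic on some open interval, then it is real analytic on $\R$.
\end{lemma}
\begin{proof}
We may discard the constant term. Let $\omega_1<\omega_2<\cdots$ be the positive numbers with $\nu(\omega_j^2)\neq0$. Their counting function is $o(\omega)$. The function $f(z)=\sum_j\nu(\omega_j^2)e^{i\omega_jz}$ is holomorphic for $\im z>0$, and $2U(t)=f(t+i0)+f(-t+i0)$. By assumption $U$ extends holomorphically from the real diameter of some disc $\mathbb D=\{|z-t_1|<\delta\}$, $t_1\in\R$, to the whole disc. The functions $f(z)$ above this diameter and $2U(z)-f(-z)$ below it have the same distributional boundary values. So $f$ extends holomorphically to $\mathbb D$.

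Fix $a\in\R$ and put $c=a+i\delta/2$. We construct an entire function $\phi$ of exponential type zero with $\phi(\omega_j)=e^{ic\omega_j}$ for all $j$. The product $P(\zeta)=\prod_j(1-\zeta^2/\omega_j^2)$ has exponential type zero. Choose $0<\eta<\pi/4$ such that $e^{ic\zeta}$ decays exponentially in the sector $|\arg\zeta|\leq\eta$, and let $\Gamma$ be its positively oriented boundary. On $\Gamma$ each factor of $P$ has modulus at least $\sin2\eta$, and at least $\exp(-2|\zeta|^2/\omega_j^2)$ if $\omega_j>2|\zeta|$. Hence $\log|P(\zeta)|\geq-o(|\zeta|)$ on $\Gamma$. Define
\begin{equation*}
\phi(\omega)=\frac1{2\pi i}\int_\Gamma\frac{P(\zeta)-P(\omega)}{\zeta-\omega}\,\frac{e^{ic\zeta}}{P(\zeta)}\,d\zeta.
\end{equation*}
The divided difference is $O(e^{\epsilon(|\zeta|+|\omega|)})$ for every $\epsilon>0$, so $\phi$ is entire of exponential type zero. Cauchy's formula gives $\phi(\omega_j)=e^{ic\omega_j}$.

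The Taylor coefficients of $\phi$ satisfy $(l!\,|\phi_l|)^{1/l}\to0$. By Cauchy's estimates, $\phi(-i\partial_z)$ acts continuously on the holomorphic functions of any open set. Thus $\phi(-i\partial_z)f$ is holomorphic in $\mathbb D$, and it equals $f(z+c)$ for $\im z>0$. Consequently $f$ extends to the disc $\mathbb D+c$, which contains the real point $t_1+a$. As $a$ is arbitrary, $f(t+i0)$ and $U$ are analytic on $\R$.
\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{main}
Let $\Omega_1,\Omega_2\subset\R^2$ be bounded convex domains with real analytic boundaries. If their Dirichlet spectra are almost isospectral, then they are identical, including multiplicities. The same holds for the Neumann spectra.
\end{theorem}
\begin{proof}
We mark the objects attached to $\Omega_i$ with a superscript $i$. By Weyl's law the two areas are equal. Hence
\begin{equation*}
w_-^1(t)-w_-^2(t)=V(t):=\sum_\lambda\nu(\lambda)S(t,\lambda)\qquad\mbox{for }t>0,
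\end{equation*}
where the series defines an odd continuous function on all of $\R$. By Theorem~\ref{reflection}, with $b=B^1-B^2$,
\begin{equation}\label{germ}
V(t)=t^4b(-t)\qquad\mbox{for small }t>0.
\end{equation}
So $U=\mathcal DV$ is analytic on an interval, and by Lemma~\ref{gap} it is analytic on $\R$. The distributions $V_l=\sum_\lambda\nu(\lambda)S_l(\cdot,\lambda)$ satisfy $V_0'=U$, $V_1'=tV_0/2$ and $V'=tV_1/4$ on $\R$, by \eqref{ladder}. Therefore $V$ is analytic on $\R$ as well, and \eqref{germ} also holds for small negative $t$. Using Theorem~\ref{reflection} once more, we get
\begin{equation}\label{transfer}
w_+^1(t)-w_+^2(t)=t^4b(t)=V(-t)=-V(t)
\end{equation}
for small $t>0$. By Theorem~\ref{exterior}, the first and last members of \eqref{transfer} agree for all $t>0$.

Applying $\mathcal D$, we see that the even distribution $U_+^1-U_+^2+U$ is supported at $t=0$. By Lemma~\ref{atoms}, the negative of its second derivative equals
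\begin{equation*}
\int\cos t\sqrt\lambda\;d\tau(\lambda),\qquad\tau=\mu^1-\mu^2+\sum_\lambda\lambda\,\nu(\lambda)\,\delta_\lambda.
\end{equation*}
A distribution supported at the origin has a polynomial Fourier transform. So the image of $\tau$ under $\lambda\mapsto\sqrt\lambda$ has a polynomial density on $(0,\infty)$, and $\tau$ has no atoms there. Since $\mu^1$ and $\mu^2$ have none, $\nu(\lambda)=0$ for every $\lambda>0$. Finally $\nu(0)=0$, because both domains are connected and carry the same boundary condition.
\end{proof}

\begin{corollary}\label{places}
Let $\Omega_1,\Omega_2$ be as in Theorem~\ref{main}, and list their Dirichlet (or Neumann) eigenvalues in increasing order with multiplicity. If
\begin{equation*}
\#\{j\leq N:\lambda_j(\Omega_1)\neq\lambda_j(\Omega_2)\}=o(\sqrt N),
\end{equation*}
in particular if there are only finitely many such $j$, then $\lambda_j(\Omega_1)=\lambda_j(\Omega_2)$ for all $j$.
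\end{corollary}
\begin{proof}
By Weyl's law the eigenvalues up to $E$ have indices $O(E)$. Each exceptional index contributes at most $2$ to the sum in \eqref{almost}, so Theorem~\ref{main} applies.
\end{proof}

For closed manifolds of odd dimension, parity takes the place of the exterior problem.

\begin{theorem}\label{odd}
Two almost isospectral closed real analytic Riemannian manifolds of odd dimension are isospectral.
\end{theorem}
\begin{proof}
We use Hadamard's theorem on the convergence of his expansion for analytic coefficients, see \cite{Hadamard} or \cite[Chapters~4 and 6]{Fr2}. For a closed analytic manifold of odd dimension it gives $t_0>0$ such that, in the region $\operatorname{dist}(x,y)<t<t_0$, the kernel of $S_0(t,-\Delta)$ equals
\begin{equation*}
\sum_{l\geq0}v_l(x,y)\big(t^2-\operatorname{dist}(x,y)^2\big)^l,\qquad\mbox{with }|v_l|\leq C^{l+1}.
\end{equation*}
Integrating over the diagonal and differentiating in $t$, we find that $U$ agrees with an odd convergent power series for small $t>0$. By Lemma~\ref{gap}, $U$ is analytic on $\R$. It is then both odd and even, so $U=0$ and $\nu=0$.
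\end{proof}

In Theorem~\ref{odd} the bound $o(\sqrt E)$ cannot be replaced by $O(\sqrt E)$. Indeed, let $\mathbb T=\prod_{i=1}^d\R/2\ell_i\mathbb Z$, with $d\geq3$ odd and $\ell_1\neq\ell_2$. Let $g_i$ be the free involution which adds $\ell_i$ to the $i$--th coordinate and changes the sign of the others. The flat manifold $\mathbb T/\langle g_i\rangle$ has heat trace
\begin{equation*}
\frac12\Tr e^{t\Delta_{\mathbb T}}+\frac12\sum_{j\in\mathbb Z}(-1)^je^{-t\pi^2j^2/\ell_i^2}.
\end{equation*}
Thus the quotients for $i=1,2$ are not isospectral, while the sum in \eqref{almost} is $O(\sqrt E)$.

We do not know whether the threshold is optimal in Theorem~\ref{main}. Yau's question for nonconvex or nonanalytic smooth domains, and for general exceptional sets of density zero, is left open.

\end{document}
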